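\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\du}{\check{\mathfrak u}}
\newcommand{\dn}{\check{\mathfrak n}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Homology of spaces of rational maps to flag varieties}
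\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homology of the space of based rational maps from $\PP^1$ to a flag variety $G/P$ is known to agree with that of the double loop space in a stable range. We determine its rational homology in all degrees, for every $G/P$ and every class of maps. The answer is an explicit finite Chevalley--Eilenberg complex for the Langlands dual group. As applications, we obtain a product formula for all Betti numbers when $G/P$ is minuscule, and the best uniform stable range for the Betti numbers.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected simple complex algebraic group and $P$ a proper parabolic subgroup. For $d\in H_2(G/P;\mathbb Z)$, let $\Rat_d(G/P)$ be the variety of morphisms $\PP^1\to G/P$ of class $d$ that send $\infty$ to the base point. These varieties also arise as moduli spaces of framed monopoles \cite{Don,Jar}. Their topology has been studied since the work of Segal \cite{Seg} and Kirwan \cite{Kir}. The basic general result is due to Boyer, Hurtubise, Mann and Milgram \cite{BHMM} (see also \cite{BHM}): there is a constant $c>0$, depending on $G/P$, such that
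\begin{equation}\label{eq:bhmm}
H_m(\Rat_d(G/P);\mathbb Z)\cong H_m(\Omega^2_0(G/P);\mathbb Z)\qquad\text{for } m\le c\min_i d_i-1.
\end{equation}
Here the $d_i$ are the coordinates of $d$ in the basis of Schubert curves.

Much less is known outside the stable range. Cohen, Cohen, Mann and Milgram \cite{CCMM} determined the homology for projective spaces. Mann and Milgram did so for Grassmannians \cite{MM1}, and studied the flag varieties of $SL_n$ \cite{MM2}. These works stratify the space of maps, and one then has to control the differentials of a spectral sequence. For general $G/P$, the intersection cohomology sheaves of Drinfeld's compactifications are known \cite{BFGM}. For full flag varieties one also knows the number of points over a finite field (see \cite{BFK}, and \cite{BEMSV} for recent motivic results in type $A$). Neither gives the Betti numbers of $\Rat_d(G/P)$. In this paper, we determine them in all cases.

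From now on, homology and sheaves have complex coefficients, and $b_m$ denotes the $m$-th Betti number.

\subsection{Main results}
The answer is expressed through the Langlands dual Lie algebra.

\begin{notation}
Fix a maximal torus $T$ and a system of positive roots. Let $B$ be the \emph{negative} Borel subgroup, and assume $P\supseteq B$. Let $\Lambda$ be the coroot lattice, $\alpha_i$ the simple coroots, and $\hgt:\Lambda\to\mathbb Z$ the linear map with $\hgt\alpha_i=1$. Let $M\supseteq T$ be the Levi factor of $P$. Its simple coroots $\alpha_j$, $j\in J$, span a sublattice $\Lambda_M$, and $H_2(G/P;\mathbb Z)=\Lambda/\Lambda_M$. We write $d=\sum_{i\notin J}d_i\alpha_i$ with $d_i\ge0$, and $|d|=\sum d_i$. Let $\Phi_P$ be the set of positive coroots that are not in $\Lambda_M$.

Let $\check{\mathfrak g}$ be the simple Lie algebra whose roots are the coroots of $G$. For each positive coroot $\beta$, choose a nonzero $y_\beta\in\check{\mathfrak g}_{-\beta}$. Put
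\[
\dn=\bigoplus_{\beta>0}\C y_\beta,\qquad \du=\bigoplus_{\beta\in\Phi_P}\C y_\beta,\qquad e=\sum_{j\in J}y_{\alpha_j}.
\]
Thus $\du$ is the nilradical of the dual parabolic subalgebra, and $e$ is a principal nilpotent element of its Levi factor.
\end{notation}

\begin{definition}\label{def:K}
Let $K_P$ be the Chevalley--Eilenberg complex of $\du$ with coefficients in the polynomial functions on the affine space $e+\du$. Explicitly, $K_P$ is the free graded-commutative algebra on generators $a_\beta,c_\beta$ ($\beta\in\Phi_P$) of homological degrees
\[
\deg a_\beta=2\hgt\beta-2,\qquad \deg c_\beta=2\hgt\beta-1 .
\]
With $a=\sum a_\beta y_\beta$ and $c=\sum c_\beta y_\beta$, its differential is given by
\begin{equation}\label{eq:diff}
\partial a=-[c,e+a],\qquad \partial c=-\tfrac12[c,c].
\end{equation}
We give $a_\beta$ and $c_\beta$ the class of $\beta$ in $\Lambda/\Lambda_M$. Then $\partial$ lowers the degree by one and preserves the class. The part $K_{P,d}$ of class $d$ is a finite-dimensional complex.
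\end{definition}

We begin with full flag varieties, where $e=0$ and $\du=\dn$.

\begin{theorem}[Full flag varieties]\label{thm:A}
For all $d$ and $m$,
\[
H_m(\Rat_d(G/B))\cong\bigoplus_{2j+k=2|d|-m}H^k(\dn;\Sym^j\dn^*)_d ,
\]
where the subscript denotes the weight space of weight $d$.
\end{theorem}

This is the case $P=B$ of our main theorem.

\begin{theorem}[All flag varieties]\label{thm:B}
For all $G$, $P$, $d$ and $m$,
\[
H_m(\Rat_d(G/P))\cong H_m(K_{P,d}).
\]
\end{theorem}

The degrees of the generators already have consequences.

\begin{corollary}\label{cor:stable}
\leavevmode
\begin{itemize}
\item[(i)] For $i\notin J$ and $m<2d_i$, we have $b_m(\Rat_d(G/P))=b_m(\Rat_{d+\alpha_i}(G/P))$.
\item[(ii)] For $m<2\min_i d_i$, we have $b_m(\Rat_d(G/P))=b_m(\Omega_0^2(G/P))$.
\item[(iii)] If $s=\dim G/P$, the total Betti number of $\Rat_d(G/P)$ is at most $2^s(|d|+1)^{s-b_2(G/P)}$.
\end{itemize}
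\end{corollary}

\subsection{Minuscule varieties}
As an application, we give closed formulas when $G/P$ is minuscule. This means that $P$ is maximal and all elements of $\Phi_P$ have the same class. Let $h$ be the Coxeter number, and let $r_k$ be the number of elements of $\Phi_P$ of height $k$. Let $\mathcal E$ be the multiset in which each integer $1\le k\le h/2$ occurs $r_k-r_{k-1}$ times.

\begin{corollary}\label{cor:minuscule}
If $G/P$ is minuscule, then
\[
\sum_{d,m\ge0}b_m(\Rat_d(G/P))\,q^mz^d=\prod_{k\in\mathcal E}\frac{1+q^{2(h-k)-1}z}{1-q^{2k-2}z}.
\]
\end{corollary}

The data are as follows. The first row is the case treated in \cite{MM1}.
\[
\begin{array}{l|c|l}
G/P&h&\mathcal E\\ \hline
\text{Grassmannian of $p$-planes in $\C^n$, } p\le n/2&n&1,2,\dots,p\\
\text{quadric of dimension }2n-2,\ n\geq 3&2n-2&1,\ n-1\\
\text{spinor variety of type }D_n&2n-2&\text{odd }k\le n-1\\
\text{Cayley plane }(E_6)&12&1,4\\
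\text{Freudenthal variety }(E_7)&18&1,5,9
\end{array}
\]

\subsection{Remarks about our results}
\subsubsection{}
The range in Corollary \ref{cor:stable}(ii) cannot be enlarged uniformly in $G/P$. The following complete computation shows this.

\begin{corollary}\label{cor:sl3}
Let $d_1,d_2\ge1$. The Poincar\'e polynomial of $\Rat_{(d_1,d_2)}(SL_3/B)$ is
\[
\begin{cases}
(1+q)(1+q^3),& d_1\ne d_2;\\
(1+q)(1+q^3+q^{2d_1}),& d_1=d_2\ge2;\\
1+q,& d_1=d_2=1.
\end{cases}
\]
\end{corollary}

Note that Corollary \ref{cor:stable} compares Betti numbers. We do not claim that a particular map induces these equalities.

\subsubsection{}
The dual group is needed. For example, $\PP^{2n-1}$ is a flag variety of both $SL_{2n}$ and $Sp_{2n}$. The two nilradicals are abelian and Heisenberg, respectively. The two dual nilradicals are both abelian, and $e$ acts on each with one Jordan block. So the two complexes agree, and for $d\geq1$ they give the homology of $S^{4n-3}$.

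\subsubsection{}
Our main input is the equivalence of Arkhipov, Bezrukavnikov and Ginzburg \cite{ABG}. Relations between maps to $G/B$ and slices or Richardson varieties for the loop group appear in \cite{BF,FKR}. It is also known that Richardson varieties compute extensions between standard sheaves \cite{RSW}. Theorem \ref{thm:A} follows quickly from these ideas, although we know of no written account of it. For $P\ne B$, our description of the space of maps involves several Richardson varieties at once, and most of our work goes into treating their union.

\subsection{Methods and organization}
Taylor expansion at $\infty$ embeds $\Rat_d(G/P)$ in a large Schubert cell of the affine Grassmannian. The image is cut out by a finite union of opposite cells. Its homology is therefore the total cohomology of the projection of a standard sheaf to a certain subcategory. We compute this projection on the coherent side of the equivalence of \cite{ABG}, where it is a Chevalley--Eilenberg complex. Finally, we show that total cohomology corresponds to taking the fiber at a principal nilpotent element. This is a purity argument: after a regrading by height, both functors are concentrated in degree zero on a family of generators with no positive extensions.

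Section \ref{sec:prelim} recalls the facts we need on the affine Grassmannian. Section \ref{sec:isom} constructs the embedding. Section \ref{sec:proof} proves the results above, using a categorical lemma that is proved in the Appendix.

\section*{Notation}
Let $N$ be the positive maximal unipotent subgroup of $G$. Let $U\subseteq N$ be the unipotent radical of the parabolic opposite to $P$; we view it as an open subset of $G/P$. The fundamental weights are $\omega_i$. Put $\cO=\C[[t]]$ and $\cK=\C((t))$. For $\mu,\nu\in\Lambda$, we write $\mu\le\nu$ if $\nu-\mu$ is a sum of simple coroots. Angle brackets denote the triangulated subcategory generated by a set of objects, and $\Hom^*$ is the sum of $\Hom$ over all shifts. Functors on sheaves are derived, and $\mathbb D_X$ is the dualizing complex of $X$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Schubert cells}
Let $\Gr=G(\cK)/G(\cO)$; see \cite{MV} for its basic geometry. Let $I\subset G(\cO)$ be the preimage of $TN$ under evaluation at $0$. Let $I^-\subset G[t^{-1}]$ be the preimage of $B$ under evaluation at $\infty$. Then $\Gr$ has three decompositions indexed by $\nu\in\Lambda$, with pieces
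\[
X_\nu=It^\nu,\qquad X^\nu=I^-t^\nu,\qquad A_\nu=N(\cK)t^\nu .
\]
The Schubert cell $X_\nu$ is $T$-equivariantly a vector space with origin $t^\nu$. The closure order on the opposite cells $X^\nu$ is the reverse of that on the Schubert cells. The set $A_\nu$ is the attracting set of $t^\nu$ for a regular dominant cocharacter. If $\nu$ is dominant, then $X_\nu=N(\cO)t^\nu$ is dense in $G(\cO)t^\nu$ and has dimension $2\hgt\nu$. In that case $t^\mu\in\overline{X_\nu}$ if and only if $\mu$ is a weight of the simple $\check{\mathfrak g}$-module of highest weight $\nu$.

Let $\cD_{\Gr}$ be the bounded derived category of complexes that are constructible along the Schubert cells and supported on finitely many of them. It is generated by the objects
\[
D_\nu=j_{\nu!}\,\C_{X_\nu}[2\dim X_\nu],\qquad j_\nu:X_\nu\hookrightarrow\Gr .
\]
With this shift, $H^*(\Gr;D_\nu)$ is $\C$ in degree $0$. The next lemma is standard; compare \cite{KL,RSW}.

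\begin{lemma}\label{lem:slice}
For $F\in\cD_\Gr$, we have $H_c^*(X^\nu;F)\cong\Hom^*(D_\nu,F)$ up to a shift.
\end{lemma}
\begin{proof}
The cell $X_\nu$ has an open neighborhood $X_\nu\times X^\nu$ on which the Schubert stratification is pulled back from $X^\nu$. So the right side is, up to a shift, the costalk of $F|_{X^\nu}$ at $t^\nu$. A one-parameter subgroup of the product of $T$ and the loop rotations preserves the Schubert cells and contracts $X^\nu$ to $t^\nu$. By the contraction principle, this costalk is $H^*_c(X^\nu;F)$.
\end{proof}

The same contraction shows that $t^\nu\in\overline{X_\mu}$ whenever $X^\nu$ meets $X_\mu$.

\subsection{Wakimoto sheaves}
Let $\kappa\in\Lambda$ be dominant. Let $N_{\pm\kappa}\subset I$ be the unipotent subgroups, generated by affine root subgroups, that map isomorphically onto $It^{\pm\kappa}I/I$. Define $m_\pm:N_{\pm\kappa}\times\Gr\to\Gr$ by $m_\pm(n,x)=nt^{\pm\kappa}x$, and put
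\[
\Psi_\kappa F=m_{+!}(\mathbb D_{N_\kappa}\boxtimes F),\qquad \Psi'_\kappa F=m_{-*}(\C\boxtimes F).
\]
On $I$-equivariant complexes, these functors are shifted convolutions with the standard sheaf of $t^\kappa$ and the costandard sheaf of $t^{-\kappa}$ on the affine flag variety. Those two sheaves are mutually inverse \cite{AB}. Hence both functors preserve $\cD_\Gr$, and $\Psi'_\kappa\Psi_\kappa D_\nu\cong D_\nu$. Since $N_{-\kappa}$ is contractible, there is a natural isomorphism
\begin{equation}\label{eq:psi}
H^*(\Gr;\Psi_\kappa'F)\cong H^*(\Gr;F).
\end{equation}

For $\nu\in\Lambda$, choose $\kappa$ so that $\nu+\kappa$ is also dominant, and set
\[
W_\nu=\Psi'_\kappa D_{\nu+\kappa}.
\]
Up to a shift and Verdier duality, this is the Wakimoto sheaf of \cite{AB,ABG}. It does not depend on $\kappa$, and $W_\nu=D_\nu$ for dominant $\nu$. By \eqref{eq:psi}, $H^*(\Gr;W_\nu)$ is $\C$ in degree $0$.

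\begin{lemma}\label{lem:nonzero}
If $\mu\le\nu$, some morphism $W_\mu\to W_\nu$ induces an isomorphism on $H^0(\Gr;-)$.
\end{lemma}
\begin{proof}
By \eqref{eq:psi}, we may assume that $\mu$ and $\nu$ are dominant. Then $X_\mu\subseteq X:=\overline{X_\nu}$. For complexes $F$ on $X$, the dual of $H^0(X;F)$ is $\Hom(F,\mathbb D_X)$. So it suffices to show that the canonical map $D_\nu\to\mathbb D_X$ induces a surjection
\[
\Hom(D_\mu,D_\nu)\to\Hom(D_\mu,\mathbb D_X)=\C .
\]
This is the induced map on degree zero costalks at $t^\mu$. Its dual is the map of stalks $\C\to H^0(j_{\nu*}\C)_{t^\mu}$, which is injective because $t^\mu\in\overline{X_\nu}$.
\end{proof}

The proof of the next lemma follows the method of \cite{AB}.

\begin{lemma}\label{lem:filtration}
The object $D_\nu$ is an iterated extension of shifts of objects $W_\mu$ with $X_\nu\cap A_\mu\neq\varnothing$. In this extension, $W_\nu$ occurs exactly once, and every other $W_\mu$ that occurs has $\dim X_\mu<\dim X_\nu$.
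\end{lemma}
\begin{proof}
If $A_\mu$ meets $X_\nu$, then $t^\mu\in\overline{X_\nu}$. So there are finitely many such $\mu$, and $\dim X_\mu<\dim X_\nu$ unless $\mu=\nu$. Choose $\kappa$ so dominant that, for each of them, $\mu+\kappa$ is dominant and
\[
t^\kappa(X_\nu\cap A_\mu)\subseteq N(\cO)t^{\mu+\kappa}=X_{\mu+\kappa}.
\]
Then the preimage of $X_{\mu+\kappa}$ in $N_\kappa\times X_\nu$ under $m_+$ is $N_\kappa\times(X_\nu\cap A_\mu)$, and these sets cover $N_\kappa\times X_\nu$. The restriction of $\Psi_\kappa D_\nu$ to $X_{\mu+\kappa}$ is a sum of shifted constant sheaves. Taking compactly supported cohomology shows that their number is $\dim H^*_c(X_\nu\cap A_\mu)$. For $\mu=\nu$ this number is $1$, since $X_\nu\cap A_\nu$ is a linear subspace of $X_\nu$. Now filter $\Psi_\kappa D_\nu$ by the Schubert cells and apply $\Psi'_\kappa$.
\end{proof}

\subsection{The coherent description}
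Let $\check B$ be the negative Borel subgroup of the adjoint group of $\check{\mathfrak g}$. Its character lattice is $\Lambda$. Regard $R=\Sym\dn^*$ as a differential graded algebra with zero differential and with $\dn^*$ in cohomological degree $2$. In the derived category of $\check B$-equivariant differential graded $R$-modules, let $L_\nu$ be the free module on one generator of weight $-\nu$ and degree $-2\hgt\nu$. Put $\cD_{\mathrm{coh}}=\langle L_\nu:\nu\in\Lambda\rangle$.

\begin{theorem}[{Arkhipov--Bezrukavnikov--Ginzburg \cite[\S9]{ABG}}]\label{thm:abg}
There is an equivalence of triangulated categories $\Theta:\cD_{\mathrm{coh}}\to\cD_\Gr$ such that $\Theta(L_\nu)\cong W_\nu$ for all $\nu\in\Lambda$.
\end{theorem}

In \cite{ABG}, the source consists of equivariant differential graded sheaves on the Springer resolution, the target is the derived category of perverse sheaves, and line bundles go to Wakimoto sheaves. To obtain the form above, restrict to the fiber $\dn$ of the Springer resolution over the base point, identify the target with $\cD_\Gr$ by \cite[\S3.3]{BGS}, and dualize both sides.

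Morphisms out of $L_\mu$ are computed by the cohomology of $\check B$, hence by a weight space of the cohomology of $\dn$. Comparing degrees with Definition \ref{def:K} gives
\begin{equation}\label{eq:hom}
\Hom(L_\mu,L_\nu[-m])=H_m(K_{B,\nu-\mu}).
\end{equation}
This vanishes for $m<0$. For $m=0$ and $\mu\le\nu$, it is a line, spanned by a monomial in the $a_{\alpha_i}$.

\section{An explicit embedding}\label{sec:isom}

In this section we fix $d$ and realize $\Rat_d(G/P)$ inside $\Gr$. The tangent bundle of $G/P$ is globally generated, so $\Rat_d(G/P)$ is smooth of pure dimension $\sum_\xi\langle\xi,d\rangle$. Here and below, $\xi$ runs over the roots of $U$; their sum vanishes on $\Lambda_M$.

\subsection{Setup}
Let $\chi=\sum_{i\notin J}\omega_i$, so that $\langle\chi,d\rangle=|d|$ and $\langle\chi,\beta\rangle\ge1$ for $\beta\in\Phi_P$. Let $V$ be the simple $G$-module with a lowest weight vector $v_0$ of weight $-\chi$. The stabilizer of $\C v_0$ is $P$. Every other weight of $V$ is $-\chi$ plus a nonempty sum of roots of $U$.

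Let $\Gamma\subset\Lambda$ be the finite set of sums of at most $|d|$ elements of $\Phi_P$, with repetitions allowed. Choose $\lambda\in\Lambda$ orthogonal to the roots of $M$ such that
\begin{equation}\label{eq:large}
\langle\xi,\lambda-\gamma\rangle>|d|\qquad\text{for all roots $\xi$ of $U$ and all }\gamma\in\Gamma .
\end{equation}
A large multiple of $\sum_{\beta\in\Phi_P}\beta$ will do. In particular, $\lambda$ is dominant. Define
\[
S=\{\lambda-\gamma:\gamma\in\Gamma\text{ has class }d\},\qquad n=\langle\chi,\lambda\rangle-|d| .
\]
Thus $\langle\chi,\nu\rangle=n$ for $\nu\in S$. Let $Z_\nu=(I\cap M(\cO))t^\nu$ be the Schubert cell of $\nu$ in $\Gr_M\subseteq\Gr$, and put
\[
X_S=\bigcup_{\nu\in S}X_\nu,\qquad Y=\bigcup_{\nu\in S}X^\nu,\qquad Z=\bigcup_{\nu\in S}Z_\nu .
\]
The set $S-\lambda$ is the set of weights of the part of class $-d$ in $\Sym\du$, which is a finite-dimensional module for the dual Levi subalgebra. Hence $Z$ is a finite union of closures of $M(\cO)$-orbits. So $Z$ is projective, and its $T$-fixed points are the $t^\nu$ with $\nu\in S$.

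\begin{lemma}\label{lem:bundle}
\leavevmode
\begin{itemize}
\item[(i)] The sets $X_S$ and $Y$ are locally closed. There is a smooth retraction $\pi:X_S\to Z$ with $\pi^{-1}(Z_\nu)=X_\nu$, whose fibers are affine spaces of dimension $r=\dim X_\lambda-\dim\Rat_d(G/P)$.
\item[(ii)] $X_S\cap Y=Z$.
\item[(iii)] $\langle D_\nu:\nu\in S\rangle=\langle W_\nu:\nu\in S\rangle$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\nu\in S$. By \eqref{eq:large}, the $\cO$-points of the unipotent radical of $P$ fix $t^\nu$. The Iwahori factorization of $I$ then gives $X_\nu=U(\cO)Z_\nu$.

The variety $Z$ lies in one component $\Gr'$ of $\Gr_M$. The attracting set of $\Gr'$ under $\lambda(\C^*)$ is $U(\cK)\Gr'$. It is locally closed, and has the retraction $\pi(ux)=x$ onto $\Gr'$. Locally on $Z$, lift points to elements $m\in M(\cK)$. The fiber of $\pi$ is then $U(\cK)/mU(\cO)m^{-1}$, and $mU(\cO)m^{-1}\subseteq U(\cO)$ by \eqref{eq:large}. Thus $X_S$ is cut out in $\pi^{-1}(Z)$ by the closed condition $u\in U(\cO)$. The lower central series of $U$ exhibits $X_S\to Z$ as a tower of affine bundles, of total rank $\sum_\xi\langle\xi,\nu\rangle=r$.

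Since $X_S$ is locally closed, $S$ is convex for the closure order on Schubert cells. It is then convex for the reverse order, so $Y$ is locally closed.

(ii) The variety $Z$ is closed and stable under $T$ and loop rotations. So if $X^\nu$ meets $Z$, then $t^\nu\in Z$ and $\nu\in S$. This proves $Z\subseteq X_S\cap Y$.

Conversely, suppose that $gt^\nu$ and $um$ represent the same point, where $g\in I^-$, $u\in U(\cO)$, $m\in M(\cO)t^{\nu'}$ and $\nu,\nu'\in S$. Every weight $\eta$ of $V$ satisfies $n+\langle\eta,\nu'\rangle\ge0$, so
\[
gv_0=t^ngt^\nu v_0\in t^num\,V[[t]]\subseteq V[[t]].
\]
But $gv_0\in V[t^{-1}]$. Hence $gv_0$ is constant, and equals $g(\infty)v_0\in\C^*v_0$. It follows that $u^{-1}v_0\in t^nmV[[t]]$. Since $mv_0\in t^{-n}\cO^\times v_0$, we get $m^{-1}u^{-1}mv_0\in V[[t]]$. The orbit map $U\to V$ of $v_0$ is a closed embedding. So $m^{-1}um\in U(\cO)$, and our point lies in $Z$.

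(iii) Let $\nu\in S$, and suppose that $A_\mu$ meets $X_\nu=U(\cO)Z_\nu$. Then $A_\mu$ meets $Z_\nu$, so $t^\mu\in Z$ and $\mu\in S$. Lemma \ref{lem:filtration} now gives the inclusion $\subseteq$. It gives the other inclusion by induction on $\dim X_\nu$.
\end{proof}

\subsection{Main construction}
\begin{proposition}\label{prop:isom}
There is an isomorphism of varieties $\Rat_d(G/P)\cong X_\lambda\cap Y$.
\end{proposition}

We prove this in three steps.

\subsubsection*{Step 1} We define a map $\iota$ from based maps to $X_\lambda$.

Let $U_\infty$ be the group of elements of $U[[t^{-1}]]$ with value $1$ at $\infty$. Note that $t^{-\lambda}U_\infty t^\lambda\subseteq U_\infty$. Put $U_\lambda=U[t]\cap t^\lambda U_\infty t^{-\lambda}$. In root coordinates, this group consists of the polynomials of degree less than $\langle\xi,\lambda\rangle$. So $u\mapsto ut^\lambda$ is an isomorphism $U_\lambda\to X_\lambda$.

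A based map $f$ sends a neighborhood of $\infty$ into $U$, so we may regard it as an element of $U_\infty$. The multiplication map $U[t]\times U_\infty\to U((t^{-1}))$ is bijective, by induction along a central series. Hence there is a unique $u\in U[t]$ with
\begin{equation}\label{eq:iota}
u\,t^\lambda f\,t^{-\lambda}\in U_\infty .
\end{equation}
Conjugating by $t^{-\lambda}$ shows that $u\in U_\lambda$. Set $\iota(f)=ut^\lambda\in X_\lambda$. This depends polynomially on finitely many Taylor coefficients of $f$, so $\iota$ is a morphism on $\Rat_d(G/P)$.

\subsubsection*{Step 2} We construct a right inverse over $X_\lambda\cap Y$.

For $x=ut^\lambda$ with $u\in U_\lambda$, consider the vector space
\[
\Sigma(x)=\{v\in V[t]:\ t^nut^\lambda v\in V[t^{-1}]\}.
\]
Its elements have the form $t^{-n}(t^{-\lambda}u^{-1}t^\lambda)t^{-\lambda}w$ with $w\in V[t^{-1}]$, so they have degree at most $|d|$. Thus $\Sigma(x)$ is the kernel of a finite matrix that depends regularly on $x$.

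If $x\in X^\nu$, we can write
\begin{equation}\label{eq:birkhoff}
ut^\lambda=g\,t^\nu k,\qquad g\in I^-,\quad k\in G(\cO)\cap G[t^{\pm1}]=G[t].
\end{equation}
Assume for the moment that
\begin{equation}\label{eq:assume}
\lambda-\nu\in\Gamma\quad\text{and}\quad\langle\chi,\lambda-\nu\rangle\le|d| .
\end{equation}
A vector $v\in V[t]$ lies in $\Sigma(x)$ exactly when $t^nt^\nu kv\in V[t^{-1}]$. By \eqref{eq:large}, $n+\langle\eta,\nu\rangle>0$ for all weights $\eta\ne-\chi$ of $V$. Therefore
\begin{equation}\label{eq:sigma}
\Sigma(x)=\{p\cdot k^{-1}v_0:\ p\in\C[t],\ \deg p\le|d|-\langle\chi,\lambda-\nu\rangle\}.
\end{equation}

Let $f_x:\PP^1\to G/P$ extend the map $t\mapsto k(t)^{-1}P$. Near $\infty$ we have $gP=g'P$ with $g'\in U_\infty$. By \eqref{eq:birkhoff},
\[
f_x=t^{-\lambda}u^{-1}g't^\lambda\in U_\infty .
\]
So $f_x$ is based, and $\iota(f_x)=x$ by \eqref{eq:iota}.

To find the class of $f_x$, let $i\notin J$, and let $v_i$ be a lowest weight vector of weight $-\omega_i$ in a simple $G$-module. Then \eqref{eq:birkhoff} gives
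\[
k^{-1}v_i=\epsilon(t)\,t^{\langle\omega_i,\lambda-\nu\rangle}f_x(t)\,v_i,\qquad \epsilon\in\C[[t^{-1}]]^\times .
\]
The left side is a nowhere vanishing polynomial vector, and the right side shows that its degree is $\langle\omega_i,\lambda-\nu\rangle$. Hence the class of $f_x$ is that of $\lambda-\nu$.

Now let $x\in X_\lambda\cap Y$, so that $\nu\in S$. Then \eqref{eq:assume} holds, $f_x\in\Rat_d(G/P)$, and $\Sigma(x)$ is a line whose generators define $f_x$ as a map to $\PP(V)$. A kernel of constant dimension on a reduced variety is a subbundle. So $x\mapsto f_x$ is a morphism $X_\lambda\cap Y\to\Rat_d(G/P)$, and it is right inverse to $\iota$.

\subsubsection*{Step 3} We show that every $f\in\Rat_d(G/P)$ arises in this way.

Let $x=\iota(f)=ut^\lambda$, let $\nu$ be such that $x\in X^\nu$, and write \eqref{eq:birkhoff}. Since $t^\nu\in\overline{X_\lambda}$, the element $\nu$ is a weight of the simple $\check{\mathfrak g}$-module of highest weight $\lambda$. As $\lambda$ is orthogonal to the roots of $M$, this module is generated from its highest weight vector by $\du$. So $\lambda-\nu$ is a sum of elements of $\Phi_P$.

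Represent $f$ by a nowhere vanishing $v\in V[t]$ of degree $|d|$. Near $\infty$ we have $v=\epsilon\, t^{|d|}fv_0$ with $\epsilon\in\C[[t^{-1}]]^\times$. Hence
\[
t^nut^\lambda v=\epsilon\cdot(ut^\lambda ft^{-\lambda})v_0 .
\]
By \eqref{eq:iota}, this is regular at $\infty$ with value in $\C^*v_0$. In particular $v\in\Sigma(x)$. Applying $g^{-1}$, we see that $t^nt^\nu kv$ also has value in $\C^*v_0$ at $\infty$. Its $v_0$-component is $t^{n-\langle\chi,\nu\rangle}$ times a polynomial, so $n\le\langle\chi,\nu\rangle$. This says $\langle\chi,\lambda-\nu\rangle\le|d|$, and so $\lambda-\nu$ has at most $|d|$ summands.

Thus \eqref{eq:assume} holds, and \eqref{eq:sigma} gives $f=f_x$. Comparing classes shows that $\nu\in S$. This proves Proposition \ref{prop:isom}. \qed

\section{Proof of our results}\label{sec:proof}

\subsection{Total cohomology as a fiber}
Regrade each equivariant $R$-module by placing an element of degree $k$ and weight $\nu$ in degree $k-2\hgt\nu$. The generator of $L_\nu$ and the coordinates $a_{\alpha_i}\in R$ then have degree $0$. So evaluation at the principal nilpotent element $e_0=\sum_iy_{\alpha_i}$, where the sum is over all $i$, is a map of graded algebras $R\to\C$. We obtain a triangulated functor
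\[
\Fib(E)=\C\otimes^{\mathbf L}_RE
\]
from $\cD_{\mathrm{coh}}$ to the derived category of vector spaces.

\begin{lemma}\label{lem:fiber}
For all $E\in\cD_{\mathrm{coh}}$ and all $k$, we have $H^k(\Gr;\Theta E)\cong H^k(\Fib E)$.
\end{lemma}
\begin{proof}
The object $E$ lies in the subcategory generated by finitely many $L_\nu$. Add to them an object $L_\sigma$ with $\sigma\ge\nu$ for all these $\nu$. By \eqref{eq:hom}, there are no positive extensions among these objects, and each $\Hom(L_\nu,L_\sigma)$ is a line.

Both $H^*(\Gr;\Theta-)$ and $H^*(\Fib-)$ send each $L_\nu$ to $\C$ in degree $0$. Both send a nonzero morphism $L_\nu\to L_\sigma$ to an isomorphism. For the first functor this is Lemma \ref{lem:nonzero}. For the second, it holds because a monomial in the $a_{\alpha_i}$ takes the value $1$ at $e_0$. Now apply Lemma \ref{lem:pure} to $E[k]$.
\end{proof}

\begin{lemma}\label{lem:projection}
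There are an object $E\in\langle L_\nu:\nu\in S\rangle$ and a morphism $E\to L_\lambda$ such that:
\begin{itemize}
\item[(i)] $\Hom^*(L_\nu,E)\to\Hom^*(L_\nu,L_\lambda)$ is an isomorphism for all $\nu\in S$;
\item[(ii)] $H^{-m}(\Fib E)\cong H_m(K_{P,d})$ for all $m$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\check B=\check B_M\ltimes\check U$, where $\check U$ has Lie algebra $\du$. Put $R_M=\Sym(\dn/\du)^*\subseteq R$. The group $\check U$ acts trivially on $R_M$. Consider the functor $p^*=R\otimes^{\mathbf L}_{R_M}-$ from $\check B_M$-equivariant $R_M$-modules to $\check B$-equivariant $R$-modules. Its right adjoint $p_*$ takes derived $\check U$-invariants, and is computed by the Chevalley--Eilenberg complex $C^*(\du;-)$.

An equivariant $R_M$-module splits according to the classes of its weights in $\Lambda/\Lambda_M$. Let $Q$ be the summand of $p_*L_\lambda$ of class $d-\lambda$. Put $E=p^*Q$, and let $E\to L_\lambda$ be adjoint to the inclusion of $Q$.

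Up to the twist by the generator of $L_\lambda$, the underlying module of $Q$ is
\[
R_M\otimes(\textstyle\bigwedge\du^*\otimes\Sym\du^*)_d .
\]
Filter it by exterior degree, and refine the filtration by $\check B_M$-stable flags. The quotients are free of rank one, on generators with weights in $-S$. Hence $E\in\langle L_\nu:\nu\in S\rangle$.

The part of $C^*(\du;R)$ of class $0$ is $R_M$. So the part of $p_*E=C^*(\du;R)\otimes_{R_M}Q$ of class $d-\lambda$ is $Q$, and $p_*E\to p_*L_\lambda$ is an isomorphism in that class. Each $L_\nu$ with $\nu\in S$ is the image under $p^*$ of a module of class $d-\lambda$. Part (i) follows by adjunction.

The fiber of $\dn\to\dn/\du$ through $e_0$ is $e+\du$. Therefore
\[
\Fib E=\C\otimes_{R_M}Q=C^*(\du;\C[e+\du])_d=K_{P,d}.
\]
After the regrading, $a_\beta$ and $c_\beta$ have cohomological degrees $2-2\hgt\beta$ and $1-2\hgt\beta$. This proves (ii).
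\end{proof}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}
\begin{proof}
Take $E$ from Lemma \ref{lem:projection} and put $F=\Theta E$. Since $\lambda$ is dominant, we obtain a morphism $F\to D_\lambda$; let $F'$ be its cone. By Theorem \ref{thm:abg} and Lemmas \ref{lem:projection} and \ref{lem:bundle}(iii),
\[
F\in\langle D_\nu:\nu\in S\rangle,\qquad\Hom^*(D_\nu,F')=0\quad\text{for }\nu\in S .
\]
Lemma \ref{lem:slice} gives $H^*_c(X^\nu;F')=0$ for $\nu\in S$, and so $H_c^*(Y;F')=0$. With Proposition \ref{prop:isom}, this yields
\begin{equation}\label{eq:one}
H_c^k(Y;F)\cong H^k_c(Y;D_\lambda)\cong H_c^{k+2\dim X_\lambda}(\Rat_d(G/P)).
\end{equation}

Let $j:X_S\to\Gr$ be the inclusion. By Lemma \ref{lem:bundle}(i), the functor $j_!\pi^*$ is fully faithful, and its image contains $D_\nu$ for $\nu\in S$. So $F\cong j_!\pi^*F_0$ for a complex $F_0$ on $Z$. Integrating along the fibers of $\pi$, and then using Lemma \ref{lem:bundle}(ii), we get
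\begin{equation}\label{eq:two}
H^{k+2r}(\Gr;F)\cong H^k(Z;F_0)\cong H^k_c(Y;F).
\end{equation}

Take $k=-m-2r$, and recall that $\dim X_\lambda-r=\dim\Rat_d(G/P)$. Then \eqref{eq:one}, \eqref{eq:two} and Poincar\'e duality give
\[
H_m(\Rat_d(G/P))\cong H^{-m}(\Gr;F).
\]
By Lemmas \ref{lem:fiber} and \ref{lem:projection}(ii), the right side is isomorphic to $H_m(K_{P,d})$. This proves Theorem \ref{thm:B}.

For $P=B$, an element of $\bigwedge^k\dn^*\otimes\Sym^j\dn^*$ of weight $d$ has homological degree $2|d|-2j-k$. This gives Theorem \ref{thm:A}.
\end{proof}

\subsection{Proof of Corollary \ref{cor:stable}}
\begin{proof}
The element $a_{\alpha_i}$ has degree $0$, so multiplication by it is an injective chain map $K_{P,d}\to K_{P,d+\alpha_i}$. The cokernel has a basis of monomials that do not involve $a_{\alpha_i}$.

For $\beta\ne\alpha_i$ we have $\hgt\beta\ge\langle\omega_i,\beta\rangle+1$, so $a_\beta$ and $c_\beta$ have degree at least $2\langle\omega_i,\beta\rangle$. The generator $c_{\alpha_i}$ has degree $1$ and occurs at most once. So the cokernel is concentrated in degrees at least $2(d_i+1)-1$. This proves (i).

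For (ii), use (i) to increase all the $d_i$ until \eqref{eq:bhmm} applies.

For (iii), note that $\Phi_P$ has $s$ elements, of which $b_2(G/P)$ are simple. A monomial of class $d$ is determined by the exponents of the $c_\beta$, and those of the $a_\beta$ with $\beta$ not simple. The former are at most $1$ and the latter at most $|d|$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:minuscule}}
\begin{proof}
Here $\du$ is abelian, so \eqref{eq:diff} reads $\partial a=[e,c]$ and $\partial c=0$. Thus $K_P$ is the free graded-commutative algebra on the complex dual to $\operatorname{ad}e:\du\to\du$. Its homology is free on the homology of that complex.

Decompose $\du$ into Jordan strings for $\operatorname{ad}e$ that are homogeneous for the height. A string occupying the heights $k,\dots,k'$ contributes an even generator of degree $2k-2$ and an odd generator of degree $2k'-1$, both of class $1$.

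Complete $e$ to a principal $\mathfrak{sl}_2$-triple in the dual Levi subalgebra. All elements of $\Phi_P$ have the same class, so the $\mathfrak{sl}_2$-weight on $\du$ is an affine function of the height. Hence all strings have the same center. The heights range from $1$ to $h-1$, so $k'=h-k$. The number of strings that start at height $k\leq h/2$ is $r_k-r_{k-1}$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:sl3}}
\begin{proof}
Index the coroots $\alpha_1,\alpha_2,\alpha_1+\alpha_2$ by $1,2,3$, and take $y_3=[y_1,y_2]$. The only generators with nonzero differential are
\[
\partial a_3=a_1c_2-a_2c_1,\qquad\partial c_3=-c_1c_2 .
\]
Let $A=\C[a_1,a_2]$, and let $K'$ be the subalgebra generated by all generators except $c_3$. It is the direct sum over $j\ge0$ of the complexes
\[
a_3^jA\longrightarrow a_3^{j-1}(Ac_1\oplus Ac_2)\longrightarrow a_3^{j-2}Ac_1c_2,
\]
where terms with a negative exponent are omitted. Up to nonzero scalars, these are the Koszul complex of $(a_1,a_2)$ and its truncations. So
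\[
H_*(K')=A\ \oplus\ \frac{Ac_1\oplus Ac_2}{A\,\partial a_3}\ \oplus\ \C[a_3]\,c_1c_2 .
\]
Its Poincar\'e polynomial in class $(d_1,d_2)$ is $1$ for $(0,0)$, is $1+q$ for $d_1\neq d_2$, and is $1+q+q^{2d_1}$ for $d_1=d_2\ge1$.

The quotient $K_B/K'$ is $K'c_3$, and the connecting map is multiplication by $\pm c_1c_2$ on $H_*(K')$. This map has rank one: it only cancels $c_3$ against $c_1c_2$, in class $(1,1)$. Adding the two contributions gives the result.
\end{proof}

\section{Further directions}
The complex $K_P$ has more structure than Theorem \ref{thm:B} uses. It is an algebra. It also has a further grading preserved by $\partial$, in which $a_\beta$ has weight $\hgt\beta-1$ and $c_\beta$ has weight $\hgt\beta$.

\begin{question}
Does the product on $H_*(K_P)$ correspond to the gluing of rational maps? Does the further grading give the mixed Hodge numbers of $\Rat_d(G/P)$?
\end{question}

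We expect that the second question can be approached through the mixed version of Theorem \ref{thm:abg}. Outside the minuscule case, Theorem \ref{thm:B} reduces each Betti number to finite linear algebra, but does not give a product formula.

\begin{question}
Is $\sum_{d,m}b_m(\Rat_d(G/P))q^mz^d$ a rational function for every $G/P$?
\end{question}

\section{Appendix: functors concentrated in one degree}
The following lemma is a special case of Bondarko's theory of pure functors for weight structures \cite{Bon}. We include a direct proof.

\begin{lemma}\label{lem:pure}
Let $E_1,\dots,E_s$ be objects of a $\C$-linear triangulated category. Assume that $\Hom(E_i,E_j[k])$ is finite-dimensional for all $k$ and zero for $k>0$, and that each $\Hom(E_i,E_s)$ is a line. Let $H$ and $H'$ be linear homological functors to vector spaces. Assume that each of them sends $E_i$ to a line, kills $E_i[k]$ for $k\neq0$, and sends nonzero morphisms $E_i\to E_s$ to isomorphisms. Then $H(E)\cong H'(E)$ for all $E\in\langle E_1,\dots,E_s\rangle$.
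\end{lemma}
\begin{proof}
Put $Q_0=E_s$. For $l\ge1$, let $Q_l$ be a cone of the evaluation map
\[
\bigoplus_i\Hom(E_i[l],Q_{l-1})\otimes E_i[l]\longrightarrow Q_{l-1}.
\]
By the vanishing of positive extensions, passing from $Q_{l-1}$ to $Q_l$ does not change $\Hom(E_i[k],-)$ for $k<l$, and kills it for $k=l$. Hence
\[
\Hom(E_i,Q_l)=\Hom(E_i,E_s),\qquad\Hom(E_i[k],Q_l)=0\quad\text{for }0\ne k\le l .
\]
Since $H$ kills $E_i[l]$ and $E_i[l+1]$, we also have $H(Q_l)=H(E_s)\cong\C$.

The pairing $H(E)\otimes\Hom(E,Q_l)\to H(Q_l)$ therefore defines a natural transformation of homological functors $H(E)\to\Hom(E,Q_l)^*$. By our assumptions it is an isomorphism for $E=E_i[k]$ with $k\le l$. A given $E$ is built from finitely many shifts of the $E_i$ by finitely many cones. By the five lemma, $H(E)\cong\Hom(E,Q_l)^*$ for all large $l$. The objects $Q_l$ do not depend on $H$, so the same holds for $H'$.
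\end{proof}

\end{document}
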